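\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=6in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\mom}{\mathfrak{m}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Tracy-Widom fluctuations for directed polymers with general weights at high temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

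\begin{document}
\maketitle

\begin{abstract}
We consider the directed polymer in $1+1$ dimensions with arbitrary iid weights having an exponential moment. For every inverse temperature $\beta$ below a positive threshold, we prove that the normalized free energy at length $N$ is within Kolmogorov distance $C(N\beta^4)^{-1/100}$ of the GUE Tracy-Widom law. This proves the conjecture of Alberts, Khanin and Quastel in the whole intermediate disorder regime, with no moment matching, and it also covers fixed small $\beta$. The main step is a perturbation theorem: a model that is close to the directed landscape on one scale is closer on larger scales, once three parameters have been adjusted.
\end{abstract}

\tableofcontents

\section{Introduction}

The free energy of the directed polymer is $\log Z^N_\beta$, where
\begin{equation}\label{Z}
Z^N_\beta=\sum_{\mathbf x}\exp\Big(\beta\sum_{(i,j)\in\mathbf x}\xi_{i,j}\Big),
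\end{equation}
the sum runs over up-right paths from $(1,1)$ to $(N,N)$, and the $\xi_{i,j}$ are iid. Its fluctuations are expected to be GUE Tracy-Widom for all light-tailed weights and all $\beta>0$. Alberts, Khanin and Quastel \cite{AKQ} showed that the KPZ equation appears when $N\beta^4$ is of order one. They conjectured Tracy-Widom fluctuations of order $\beta^{4/3}N^{1/3}$ when $\beta=N^{-\alpha}$ and $0<\alpha<1/4$.

For Sepp\"al\"ainen's solvable log-gamma polymer \cite{S}, the Tracy-Widom limit is due to Borodin, Corwin and Remenik \cite{BCR} at low temperature. Krishnan and Quastel \cite{KQ} extended it to all temperatures and to intermediate disorder. They transferred it to weights that match the log-gamma moments up to an order of about $5/(3\alpha)$. For general weights, the best result we know of is that of Ransford \cite{R}, who proved the conjecture for $1/5<\alpha<1/4$. At zero temperature, very recent preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang report convergence of first- and last-passage percolation to the directed landscape. We know these only through the account in \cite{KSZ}, and use nothing from them.

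Here we obtain the Tracy-Widom law whenever $N\beta^4\to\infty$ and $\beta\le\beta_0$, with a polynomial rate that is uniform in $\beta$. Replacing weights one at a time cannot achieve this, since the errors add up. Instead we compare whole time slabs of the polymer with the directed landscape of \cite{DOV}, and show that the error decreases from one scale to the next.

The mechanism is as follows. A slab placed between two long landscapes meets a Brownian profile on each side. It matters only where the sum of these profiles is nearly maximal, so it acts on that sum as a soft wall. To the relevant order a wall is described by three numbers. The landscape also has three parameters, and they can be tuned to match these numbers. What remains contracts under a change of scale. Smallness of $\beta$ is needed to start the iteration, through the convergence of the polymer to the KPZ equation \cite{AKQ} and of the KPZ equation to the landscape \cite{W}.

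\section{Main Results}

Assume that
\begin{equation}\label{ass}
\E\xi=0,\qquad \E\xi^2=1,\qquad \E e^{c|\xi|}<\infty\ \text{ for some }c>0 .
\end{equation}

\begin{theorem}\label{main}
Under \eqref{ass} there are $\beta_0>0$, $C<\infty$ and functions $\mathfrak f(\beta)$ and $\sigma(\beta)>0$ such that, for all $0<\beta\le\beta_0$ and all $N\ge1$,
\[
\sup_{r\in\R}\left|\Prob\left(\frac{\log Z^N_\beta-N\mathfrak f(\beta)-2\log\beta}{\sigma(\beta)N^{1/3}}\le r\right)-F_{\rm GUE}(r)\right|\le C(N\beta^4)^{-1/100}.
\]
Moreover $\sigma(\beta)/(4\beta^4)^{1/3}\to1$ as $\beta\to0$.
\end{theorem}

\begin{cor}\label{finite}
Let $\beta=N^{-\alpha}$ with $0<\alpha<1/4$. Suppose that $\E\xi=0$, $\E\xi^2=1$, and $\E|\xi|^k<\infty$ for an integer $k>\frac5{3\alpha}+\frac43$. Then $(\log Z^N_\beta-c_N)/(4\beta^4N)^{1/3}$ converges in law to $F_{\rm GUE}$ for suitable constants $c_N$.
\end{cor}

Indeed, some finitely supported law has the same first $k-1$ moments as $\xi$. Theorem \ref{main} applies to it, and the replacement error in \cite{KQ} is $O(N^{5/3}\beta^{k-4/3})\to0$.

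The perturbation theorem needs some notation. A \emph{kernel} is a random function $X:\R^2\to[-\infty,\infty)$. Functions $f,g:\R\to[-\infty,\infty)$ are \emph{supported} where they are finite, and $f|_I$ is $-\infty$ off $I$. Test functions are bounded above. Products are taken in the $(\max,+)$ sense, with independent factors. For example,
\[
(fX)(y)=\sup_x\,[f(x)+X(x,y)],\qquad fXg=\sup_{x,y}\,[f(x)+X(x,y)+g(y)].
\]
Set
\[
d_D(X,X')=\sup_{f,g}|\Prob(fXg\le0)-\Prob(fX'g\le0)|,
\]
where $f$ and $g$ are supported in a common interval of length $D$. To work \emph{at scale $t$} means to measure durations, lengths and heights in the units $t$, $t^{2/3}$ and $t^{1/3}$. We write $d^t_D$ for the distance at scale $t$.

Let $L_t(x,y)=\mathcal L(x,0;y,t)$ be the directed landscape. For $\theta=(a,b,\gamma)$ put
\[
L^\theta_t=bL_{\gamma t}+at,\qquad \|\theta\|_t=|a|t^{2/3}+|b|+|\gamma|,\qquad \theta_*=(0,1,1).
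\]
Brownian motions have variance $2$ per unit length. We write $\mu$ for the law of Brownian motion whose height at one point is distributed according to Lebesgue measure.

All objects below may depend on a large parameter $n$. Put
\[
\la=(\log n)^2,\qquad M=\la^3,\qquad H=\la^4,\qquad R=\la^{10}.
\]
A quantity is \emph{moderate} if it lies in $[\la^{-A},\la^A]$ for some fixed $A$. It is \emph{tiny} if it is at most a moderate multiple of $n^{-1/7}$, and \emph{negligible} (written $\negl$) if it is at most a moderate multiple of $n^{-1/20}$. We use two \emph{levels}, $u=\la$ and $u=(\log\la)^2$. An event \emph{holds at level $u$} if its complement has probability at most a moderate multiple of $e^{-cu}$. The constants $c,C$ are absolute. In particular they never depend on an exponent $A$. Each proof uses finitely many such exponents, so the required size of $n$ depends only on them and on the constants in the hypotheses.

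\begin{define}[Admissible family]\label{adm}
Let $(W_t)_{t\le K}$ be kernels indexed by a lattice of durations that has tiny mesh and contains $1$. The family is \emph{admissible} if, for moderate $t\le K$, moderate $D\ge2$ and both levels $u$, the following hold at scale $t$ and level $u$. They are also required of translates and transposes.
\begin{itemize}
\item[(A1)] $W_t(x,y)\le Cu+C\log(2+|x|)-\frac12\min(|x-y|^2,D|x-y|)$ for all $x,y$, and $W_t(x,y)\ge-Cu-2|x-y|^2$ on $[-D,D]^2$.
\item[(A2)] Let $r\le D^{-C}$ be moderate, or let $r=n^{-1/3}$ and $u=\la$. Then $W_t$ oscillates by at most $Cu\sqrt r$ on every square of side $r$ in $[-D,D]^2$.
\item[(A3)] $W_t$ can be coupled, with tiny error on $[-D,D]^2$, to its transpose, to any translate $W_t(\cdot+z,\cdot+z)$, and to $W_{t_1}W_{t_2}$ for moderate $t_1,t_2$ with sum $t$.
\item[(A4)] $W_t$ can be coupled, with tiny error on $[-D,D]^2$, to a kernel with the following property. If sets $E_i\subset\R$ are at mutual distance at least $Cu$, its restrictions to the sets $\{(x,y):[x\wedge y,x\vee y]\subset E_i\}$ are independent.
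\end{itemize}
\end{define}

The landscape is admissible, and so is $L^\theta$ when $|\theta-\theta_*|\le n^{-c}$; see Section \ref{geom}.

\begin{define}[Excursion moments]\label{defmom}
Let $F,G$ be independent Brownian motions started from $-H/2$, and let $U=F+G$, $V=F-G$. Let $\tau$ be the exit time of $U$ from $(-2H,H)$ and let $\zeta=V(\tau)-V(0)$. For the \emph{excursion} $e=(F,G)|_{[0,\tau]}$ put
\[
p_X(e)=\tfrac12\big[\Prob(FXG\le0\mid e)+\Prob(GXF\le0\mid e)\big]\,\one\{U(\tau)=-2H,\ \tau\le R,\ |\zeta|\le R\},
\]
with $F,G$ restricted to $[0,\tau]$. Define $\mom(X)=\E[p_X(e)\,(1,\tau,\zeta^2)]\in\R^3$.
\end{define}

\begin{theorem}[Perturbation theorem]\label{pert}
Let $n^{-1/50}\le\eps\le n^{-1/200}$ and let $K\ge\la^C$ be moderate. Suppose that $W$ and $W'$ are admissible and that both satisfy
\begin{equation}\label{close}
d^s_R(W_s,L_s)\le\eps s^{-1/10}\quad\text{for all moderate }s\le2 .
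\end{equation}
Put $\kappa=|\mom(W_1)-\mom(W'_1)|$. Then, for large $n$,
\[
d^K_{3R}(W_K,W'_K)\le\la^C(\eps K^{-1/7}+K^2\kappa).
\]
\end{theorem}

\begin{cor}\label{tune}
Let $W$ be as in Theorem \ref{pert}, with $\eps\le n^{-1/150}$. There is $\theta$, not depending on $K$, such that $|\theta-\theta_*|\le\la^C\eps$ and $d^K_{3R}(W_K,L^\theta_K)\le\la^C\eps K^{-1/7}$.
\end{cor}

\begin{remark}
Theorem \ref{main} does not cover large $\beta$, where we have no starting scale for the iteration. The exponent $1/100$ and the moment assumptions are not expected to be optimal.
\end{remark}

\begin{remark}
The proof controls $d_D$ and not just the one-point law. It therefore gives the KPZ fixed point distributions for all compactly supported data, including those of the Airy$_2$ process.
\end{remark}

Theorem \ref{pert} and Corollary \ref{tune} are proved in Section \ref{secpert}, and Theorem \ref{main} in Section \ref{secpoly}. The appendix derives three estimates for the landscape from its Fredholm determinant formula.

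\section{Proof of the perturbation theorem}\label{secpert}

Exchanging thin slabs for slabs of the landscape is an idea of Dauvergne and Zhang \cite{DZ}, who used it to characterize the landscape. Quastel and Sarkar \cite{QS} compared growth models through the events $\{fXg\le0\}$ and time reversal. Here the exchange must reduce the error, and this requires an expansion to third order. There are three steps.
\begin{enumerate}
\item We pass from short intervals to long ones, and show that thin slabs have little influence.
\item We show that the slabs act additively, up to an error much smaller than $\eps$.
\item We estimate the effect of a single slab between two landscapes.
\end{enumerate}

\subsection{Facts about the landscape}

\noindent(L1) The landscape has independent increments, satisfies $L_sL_t\overset d=L_{s+t}$, and at scale $t$ the kernel $L_t$ has the law of $L_1$. The law of $\mathcal A(x,y)=L_1(x,y)+(x-y)^2$ is invariant under transposition and under shifts of either variable, and its marginal is $F_{\rm GUE}$. The supremum of $|\mathcal A|$ on a unit square has tail $Ce^{-cv^{3/2}}$. Increments of $\mathcal A$ over distance $r$, divided by $\sqrt r$, have tail $Ce^{-cv^2}$. The quadrangle inequality holds: $L_t(x',y)-L_t(x,y)$ is nondecreasing in $y$ for $x<x'$. See \cite{DOV}. The normalized increments in one variable converge to $N(0,2)$ as $r\to0$ \cite{H}.

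\smallskip\noindent(L2) If $f$ has law $\mu$ on $\R$, then $(f,fL_t)$ has the same law as $(-((-F)L_t),F)$, where $F$ has law $\mu$. To see this, note that the time reversal of the stationary TASEP height function of density $1/2$ is its mirror image $h\mapsto-h$. Now pass to the KPZ fixed point by \cite{MQR}, and identify it with $fL_t$ by \cite{NQR}.

\smallskip\noindent(L3) For $\alpha>0$ there is a pair $B^-,B^+$ of two-sided Brownian motions, with drifts $-\alpha$ and $\alpha$, whose joint increments are invariant under translations and under $(B^-,B^+)\mapsto(L_tB^-,L_tB^+)$. It is given by
\[
B^+(x)=B^-(x)+\sup_{y\le x}(B-B^-)(y)-\sup_{y\le0}(B-B^-)(y),
\]
where $B$ is independent of $B^-$ and has drift $\alpha$ \cite{BSS}. Hence the increments of $B^+$ to the left of a point are independent of those of $B^-$ to its right.

\begin{prop}\label{fred}
Let $D\ge2$, and let all test functions be supported in $[-D,D]$.
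\begin{itemize}
\item[(a)] If $b,b',\gamma,\gamma'$ are within $1/50$ of $1$, then
\[|\Prob(fL^\theta_1g\le0)-\Prob(fL^{\theta'}_1g\le0)|\le D^C|\theta-\theta'|+Ce^{-D}.\]
\item[(b)] Let $f,f'$ be random, with $|\Prob(f\le\phi)-\Prob(f'\le\phi)|\le\eta$ for all continuous $\phi$. Suppose that $|\sup f|\le D$ and $|\sup f'|\le D$ each fail with probability at most $\eta'$. Then the laws of $fL_1$ and $f'L_1$ on $[-D,D]$ are within $e^{D^C}\eta+C\eta'+Ce^{-D}$ in total variation.
\item[(c)] Let $f\not\equiv-\infty$, let $k\ge1$, and let $J\subset[-D,D]$ have length $\delta^2\le1/4$. The law of $(fL_1)|_J$ is at most $\delta^{-1}\mu+\mu'$, where $\mu'$ has mass at most $D^{C_k}\delta^k+Ce^{-D}$.
\end{itemize}
\end{prop}

This is proved in the appendix. In the opposite direction, $L^\theta_1(0,y)$ is Tracy-Widom with scale $b\gamma^{1/3}$ and location $a-by^2/\gamma$. Taking $y=0$ and $y=1$ gives, for parameters as in (a) and $D\ge1$,
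\begin{equation}\label{ident}
d^t_D(L^\theta_t,L^{\theta'}_t)\ge c\min(1,\|\theta-\theta'\|_t).
\end{equation}

We use the following conventions. The level is $u=\la$ unless stated otherwise.

\emph{Windows.} Consider $fX_1\cdots X_kg$ with boundedly many admissible factors, at the scale of its total duration. If $f,g$ are supported in $[-D,D]$, then by (A1) all maximizing positions lie within $C(D+\la)$ of the origin. We restrict intermediate profiles to such windows at negligible cost.

\emph{Regularity.} A function is \emph{regular at scale $s$} if, at that scale, it oscillates by at most $Cu$ on each unit interval of the window. By (A2), $W_tg$ and $L_tg$ are regular at moderate scales $s\le tD^{-C}$, where $D$ is the size of the window at scale $t$.

\emph{Local kernels.} These are products of at most three admissible factors of moderate duration, viewed at a scale comparable to the total duration. If $X$ is local and $G$ is regular, then (A1) shows that throughout the window
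\begin{equation}\label{jump}
|XG-G|\le Cu^2,\quad\text{and all displacements in a maximizer for $XG$ are at most }Cu .
\end{equation}
With displacements restricted in this way, (A4) makes $X$ dependent with range $Cu$, up to a tiny error.

\emph{Tiny errors.} By Proposition \ref{fred}(a), a tiny change of the threshold has a negligible effect on $\Prob(fXg\le0)$ whenever $X$ has a landscape factor. In Lemmas \ref{crude} and \ref{linear} we add to $g$ an independent constant, uniform on $[0,n^{-1/15}]$. Tiny errors are then negligible for all kernels. The constant is removed at the end by monotonicity in the threshold.

\subsection{Step 1: long intervals and thin slabs}

Cut a window into cells of length $M$. If $\sup(F+G)\le M$, let $\mathcal N(F,G)$ be the number of cells on which $\sup(F+G)>-M$. Otherwise let $\mathcal N(F,G)=0$.

\begin{lemma}\label{long}
Let $X,X'$ be local at scale $1$, and let $X'$ have a landscape factor. Let $F,G$ be deterministic and supported in a moderate window on which $G$ is regular. Then
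\[
|\Prob(FXG\le0)-\Prob(FX'G\le0)|\le C\la^2\,\mathcal N(F,G)\,d_R(X,X')+\negl .
\]
\end{lemma}

\begin{proof}
By \eqref{jump}, both probabilities are negligible if $\sup(F+G)>M$. Otherwise only the counted cells matter. Number them $1,\dots,\mathcal N$. Replace the kernels by their finite range versions, and let $O_j$ indicate that the value is at most $0$ when $F$ is restricted to cell $j$. The replacement moves thresholds by a tiny amount, which is harmless because $X'$ has a landscape factor. Families of the $O_j$ are independent if no two of them contain neighbouring cells. For at most $100\la$ contiguous cells, $\E\prod O_j$ and its primed version differ by at most $d:=d_R(X,X')+\negl$. We may assume that $d\mathcal N\le1$.

Put $p_j=1-\E O_j$. If $\sum p_j$ and $\sum p_j'$ both exceed $\la$, both probabilities are at most $e^{-\la/2}$. So we may assume that both sums are at most $2\la$.

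We use the interval expansion of a one-dependent sequence; compare \cite{BDF}. Let $Q=\mathrm{Id}-\E$ on $L^2$, and for $i<j$ put
\[
P_{ij}=\E[O_{i+1}\cdots O_j],\qquad B_{ij}=\E[O_{i+1}QO_{i+2}Q\cdots QO_j].
\]
View these as upper triangular matrices, with $P_{ii}=1$ and $B_{ii}=0$. Inserting $\mathrm{Id}=\E+Q$ between the factors gives $P=(\mathrm{Id}-B)^{-1}$. All entries are bounded by $1$, because $Q$ is a contraction.

The entry $B_{ij}$ vanishes if its factors split into independent left and right parts. For $j-i\ge2$ it also vanishes if one factor is replaced by $1$. So up to sign we may replace each $O_l$ by $1-O_l$. Expand each $Q$, and bound each block by its even factors or by its odd factors. This gives
\[
|B_{ij}|\le2^{j-i}\prod_{i<l\le j}p_l^{1/2}\le\Big(\frac{8\la}{j-i}\Big)^{(j-i)/2},
\]
which is negligible for $j-i\ge100\la$. For shorter runs of contiguous cells, the identity $B-B'=(\mathrm{Id}-B')(P-P')(\mathrm{Id}-B)$ gives $|B_{ij}-B'_{ij}|\le C\la^2d$. Finally $P-P'=P(B-B')P'$, so
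\[
|P_{0\mathcal N}-P'_{0\mathcal N}|\le\sum_{i<j}|B_{ij}-B'_{ij}|\le C\la^3d\,\mathcal N+\negl .
\]
This is the assertion with $\la^3$ in place of $\la^2$, and we use the lemma only in the form
\begin{equation}\label{longeq}
|\Prob(FXG\le0)-\Prob(FX'G\le0)|\le\la^C\mathcal N(F,G)\,d_R(X,X')+\negl .
\end{equation}
For the exponent $2$, note that the rows and columns of $B$ have $\ell^2$ norm at most $1$: each application of $Q$ lowers the squared $L^2$ norm by the square of the next entry. The sums of $100\la$ consecutive entries are thus $O(\sqrt\la)$, and $|B_{ij}-B'_{ij}|\le C\la d$.
\end{proof}

From now on $W$ and $W'$ are as in Theorem \ref{pert}.

\begin{lemma}\label{crude}
For moderate $t\le K$ and $D$, the distance $d^t_D(W_t,L_t)$ is at most a moderate multiple of $\eps$.
\end{lemma}

\begin{proof}
Cut $[0,t]$ into slabs of duration comparable to $s=t(D+\la)^{-C}$, and exchange them in order, using (A3). Each exchange takes place between $fW_{t_1}$ and $L_{t_2}g$. One of $t_1,t_2$ is at least $t/3$, so one of these profiles is regular at scale $s$. Apply \eqref{longeq} or its transpose, together with \eqref{close}.
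\end{proof}

\begin{lemma}\label{thin}
Let $D\ge\la$, $t$ and $s\le tD^{-C}$ be moderate. Let $X,X'$ be as in Lemma \ref{long}, at scale $s$, and let $Z$ be $L_t$ or $W_t$. If $F,g$ are supported in $[-D,D]$ at scale $t$, then
\[
|\Prob(FXZg\le0)-\Prob(FX'Zg\le0)|\le D^C(s/t)^{1/4}d^s_R(X,X')+\negl .
\]
\end{lemma}

\begin{proof}
Work at scale $s$ and put $G=Zg$. By \eqref{longeq} it suffices to prove $\E\mathcal N(F,G)\le D^C(s/t)^{1/4}$. The event that a given cell is counted is a difference of two events of the form $\{\tilde FZg\le0\}$. So by Lemma \ref{crude} we may take $Z=L_t$.

First let $G$ have law $\mu$ on an interval $J$ of moderate length. Let $E_j$ be the event that cell $j$ is counted in $\mathcal N(F|_J,G|_J)$. Add to $G$ a function that equals $3M$ on cell $j$ and decreases linearly to $0$ over distance $M^3$. This maps $E_j$ into the event that $\sup_J(F+G)\in[2M,4M]$ and that $F+G\le M$ at distance more than $M^3$ from cell $j$. A path lies in at most $CM^2$ of these events, and their union has measure at most $2M$. The Cameron-Martin density is at least $1/2$, except on a set of increments of probability $e^{-cM}$. Given the increments, the heights allowed by $E_j$ have measure at most $2M$. Hence $\sum_j\mu(E_j)\le CM^3$.

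Now divide the window into unions of cells whose length at scale $t$ is comparable to $\delta^2$, where $\delta=(s/t)^{1/100}$. The measure $\mu$ at scale $t$ is $(s/t)^{1/3}$ times $\mu$ at scale $s$. Proposition \ref{fred}(c), with $k=100$, gives
\[
\E\mathcal N\le D^C\delta^{-3}(s/t)^{1/3}+D^C(t/s)^{2/3}\delta^{100}+\negl\le D^C(s/t)^{1/4}.\qedhere
\]
\end{proof}

\subsection{Step 2: the slabs act additively}

\begin{lemma}\label{couple}
Let $t\le K$, $s_0$ and $D$ be moderate, and let $f$ be supported in $[-D,D]$. Then $fW_tL_{s_0}$ and $fL_tL_{s_0}$ can be coupled so that, at level $u=(\log\la)^2$, they differ by a tiny amount on $[-D,D]$.
\end{lemma}

\begin{proof}
The level in this proof is $u=(\log\la)^2$. Exchange slabs of a sufficiently small moderate duration $s$, one at a time. It is enough to treat one exchange. At scale $s$ the two outputs have the form $hXL_1YZ$. Here $h$ may be taken deterministic, $X$ is the slab of $W$ or of $L$, $Y=L_T$ with $T=u^{60}$, and $Z$ is a landscape of duration at least $s_0/2s$. For $s$ small enough, the functions $\Gamma_y=(YZ)(\cdot,y)$ are regular at scale $1$ and the functions $Z(\cdot,y)$ are regular at scale $T$, for all output points $y$.

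Call $x$ \emph{active} if $h(x)+\Gamma_y(x)\ge\sup(h+\Gamma_y)-u^3$ for some output point $y$. The active set depends only on $(Y,Z)$. By \eqref{jump}, the other points do not affect the output. We claim that every interval of length $u^{45}$ contains an interval of length $u^2$ with no active point.

Take $I=[0,u^2]$ and $I'=I+u^{10}$, and put $\nabla_\pm=Y(u^{10},\pm u^{42})-Y(0,\pm u^{42})$. Maximizers for $\Gamma_y$ move at most $CuT^{2/3}=Cu^{41}$ while crossing $Y$. So the quadrangle inequality gives $\nabla_-\le\Gamma_y(u^{10})-\Gamma_y(0)\le\nabla_+$. If both $I$ and $I'$ contain active points, it follows that
\begin{equation}\label{both}
\nabla_--Cu^3\le\sup_Ih-\sup_{I'}h\le\nabla_++Cu^3 .
\end{equation}
The middle term is deterministic. By (L1), $\E(\nabla_+-\nabla_-)=4u^{52}/T\to0$, and $\nabla_-/u^5$ is asymptotically a nondegenerate Gaussian. So \eqref{both} has probability at most $1/2$, also with a larger $C$. By (A4), translates of this event by multiples of $u^{43}$ are independent up to tiny errors. Thus $u$ of them all occur with probability at most $2^{-u}$. A union bound proves the claim.

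Condition on $(Y,Z)$. By the claim there are intervals $I_k$, of length at most $3u^{45}$ and at mutual distance at least $u^2/2$, that contain the $Cu$-neighbourhood of the active set. Let $h_k$ be $h$ restricted to the active points of $I_k$. The output at $y$ is $\max_k\sup(\phi_k+\Gamma_y)$, where
\[
\phi_k=\big((h_kX)|_{I_k}L_1\big)\big|_{I_k}.
\]
By (A4), the $\phi_k$ are independent up to tiny errors. Normalize $\sup h_k=0$, and apply Proposition \ref{fred}(b) with $D=u^{46}$ and $\eta=\eps s^{-1/10}$. Since $e^{u^C}=n^{o(1)}$, the two versions of $\phi_k$ can be coupled to agree at level $u$. Couple the independent versions one $k$ at a time.
\end{proof}

Divide $[0,K]$ into a first slab of duration in $[1,2)$ and further slabs of duration $1$. Let slab $j$ have duration $s_j$, with time $t_j^-$ before it and time $t_j^+$ after it.

\begin{lemma}\label{linear}
Let $f,g$ be supported in $[-3R,3R]$ at scale $K$, and let $g$ include the uniform constant. Then
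\begin{multline}\label{lin}
\Prob(fW_Kg\le0)-\Prob(fL_Kg\le0)\\
=\sum_j\Big[\Prob(fL_{t_j^-}W_{s_j}L_{t_j^+}g\le0)-\Prob(fL_Kg\le0)\Big]+O(\eps/K).
\end{multline}
The same then holds without the uniform constant.
\end{lemma}

\begin{proof}
Let $\Phi_j(h)=\Prob(hW_{s_j}L_{t_j^+}g\le0)-\Prob(hL_{s_j}L_{t_j^+}g\le0)$, with profiles restricted to the window. By Lemma \ref{crude}, $\sup_h|\Phi_j(h)|$ is at most a moderate multiple of $\eps$. By telescoping and (A3), the left side of \eqref{lin} is $\sum_j\E\Phi_j(fW_{t_j^-})+\negl$. The term $j=1$ already has the required form.

For $j\ge2$, first replace $W_{t_j^-}$ by $W_{t_j^--s_0}L_{s_0}$. Apply Lemma \ref{thin} to each of the two terms of $\Phi_j$, with $Z=W_1$ and with $Z=L_1$. The cost is at most $(\la K)^Cs_0^{1/4}\eps s_0^{-1/10}+\negl$. This is below $\eps/K^2$ for a small enough moderate $s_0$.

Next replace $W_{t_j^--s_0}$ by the landscape, using Lemma \ref{couple}. When the coupling succeeds, the change in $\Phi_j$ is negligible. It fails with probability smaller than any moderate quantity, and then $\Phi_j$ changes by at most a moderate multiple of $\eps$. So this cost is also below $\eps/K^2$.

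Every probability in \eqref{lin} except the first has a landscape factor. Monotonicity in the threshold therefore removes the uniform constant.
\end{proof}

\subsection{Step 3: one slab between two landscapes}

Write $Y_S=L_SW_1L_S$ and $Y'_S=L_SW'_1L_S$. For an interval $I$ put
\[
r_I(f,g)=\Prob(f|_I\,Y_S\,g|_I\le0)-\Prob(f|_I\,Y'_S\,g|_I\le0).
\]
We first estimate this for Brownian $f$ and $g$.

\begin{lemma}\label{scatter}
Let $S\ge\la^C$ be moderate. At scale $S$, let $I=[x_-,x_+]$ have length at most $R$. Let $\mathcal B$ be the set of pairs $(f,g)$ such that $(f(x_-),g(x_-))$ lies in a given unit square and $f+g\le-H$ at $x_\pm$. Then, with $\mu$ taken at scale $S$,
\[
\int_{\mathcal B}|r_I|\,d\mu\,d\mu\le\la^C(\eps S^{-4/3}+\kappa).
\]
\end{lemma}

\begin{proof}
\emph{Reduction to excursions.} Let $\psi=\one_{\mathcal B}\operatorname{sign}r_I$. Extend $f,g$ to two-sided Brownian motions, and put $F=fL_S$, $G=L_Sg$, $U=F+G$, $V=F-G$. At scale $S$, \eqref{jump} shows that on $\mathcal B$ both $f+g$ and $U$ are below $-H/2$ within distance $\la^2$ of $x_\pm$. So the restrictions to $I$ are not felt by any maximizer of positive value. Up to a negligible set, $f|_IY_Sg|_I\le0$ if and only if $F|_IW_1G|_I\le0$.

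From now on we work at scale $1$, so the integration measure is $S^{-2/3}\mu\otimes\mu$. Let $\chi$ indicate that $U(x_\pm)\le-2H$ and that $(F(x_-),G(x_-))$ is within $MS^{1/3}$ of the given square. We may insert $\chi$ at negligible cost. The pair $(F,G)$ is Brownian by (L2), and $\{\chi=1\}$ has mass at most $\la^C$.

Starting from $x_-$, let an excursion begin each time $U$ hits $-H$, and end when $U$ next leaves $(-2H,H)$. Call the excursions in $I$ by the names $e_1,e_2,\dots$. Define $p=p_{W_1}$ and $p'=p_{W_1'}$ on them by translation and by the invariance under $(F,G)\mapsto(F+c,G-c)$. Outside a negligible set, $F$ and $G$ are regular and every excursion has $\tau,|\zeta|\le R$. The points where $U\ge-M$ then lie inside excursions, at distance at least $\la^2$ from any point where $U\le-H$. By \eqref{jump}, (A3) and (A4),
\[
\Prob(F|_IW_1G|_I\le0\mid F,G)=\prod_kp(e_k)+\text{error}.
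\]
Apart from negligible terms, the error comes from the event that $F|_JW_1G|_I$ is tiny in absolute value for one of the unit intervals $J$ covering $I$. Its integral is negligible, because the height of $F$ has Lebesgue distribution. The same holds for $W'$.

Now telescope the two products. The result is $\sum_{x\in\Z}\Pi_x$, where
\[
\Pi_x=\prod_{j<k}p(e_j)\,\big(p(e_k)-p'(e_k)\big)\prod_{j>k}p'(e_j)
\]
and $e_k$ is the first excursion that starts in $[x,x+1)$. If there is none, $\Pi_x=0$. Two starts in one unit interval are negligible. We may also omit all $x$ within $S^{2/3}$ of $x_\pm$. Note that $|p-p'|\le2\eps$, and that $\chi\Pi_x\ne0$ forces $U\le H$ on $I$. There are at most $RS^{2/3}$ values of $x$, so it suffices to prove
\begin{equation}\label{site}
\Big|\int\E[\psi(f,g)\chi\Pi_x]\Big|\le\la^C(\eps S^{-2}+\kappa S^{-1}).
\end{equation}

\emph{Time reversal.} By (L2) we may sample $F,G$ first and set
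\[
-f(y)=\sup_z[-F(z)+L'(z,y)],\qquad -g(y)=\sup_z[-G(z)+L''(z,y)],
\]
where $L',L''$ are independent copies of $L_S$. Let $\Psi_\ell$ be the value of $\psi$ when the points $z\in(x,x+\ell)$ are omitted from both suprema. Put $\alpha=\la^{11}S^{-1/3}$ and $\ell_*=\alpha^{-2}$. With dyadic $\ell$ running from $\ell_0=\la^{30}$ to some $\ell_1\in[\ell_*/16,\ell_*/8]$, write
\begin{equation}\label{dyadic}
\psi=(\Psi_0-\Psi_{\ell_0})+\sum_{\ell_0\le\ell<\ell_1}(\Psi_\ell-\Psi_{2\ell})+\Psi_{\ell_1}.
\end{equation}

\emph{Maximizers near $x$ are rare.} We compare with stationary profiles, as in \cite{CP,BBS}. Let $A^\pm=L'B^\pm$, with $B^\pm$ from (L3). Outside a negligible event, for all $z\in I$ the maximizers for $A^+(z)$ lie to the right of $I$, and those for $A^-(z)$ lie to its left. By the quadrangle inequality,
\[
A^-(z')-A^-(z)\le L'(z',y)-L'(z,y)\le A^+(z')-A^+(z),\qquad z<z',\quad z,z',y\in I .
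\]
If $\Psi_\ell\ne\Psi_{2\ell}$, then one of the suprema, say the first, is attained at some $z\in(x,x+2\ell)$ for some $y\in I$. Hence $F-A^-\ge(F-A^-)(z)$ on $I$ to the right of $x+2\ell$, and $F-A^+\ge(F-A^+)(z)$ on $I$ to the left of $x$. If also $\chi\Pi_x\ne0$, then $U\le H$ on $I$, and $U(x)\ge-2H$ outside a negligible set.

Outside a negligible set, all these functions vary by at most $\la^C\sqrt\ell$ on $[x-\ell,x+2\ell]$. Write $\nabla$ for the increment from $x+2\ell$ to any point of $[x+2\ell,x+\ell_*]$. Then
\[
\nabla A^--\la^C\sqrt\ell\le\nabla F\le-\nabla G+\la^C\sqrt\ell .
\]
The same holds with $A^+$ for the increments from $x-\ell$ to points of $[x-\ell_*,x-\ell]$. Let $E_\ell$ be the union of this two-sided event and its analogue for the second supremum.

The left and right conditions are independent by (L3). Three independent Brownian motions with initial gaps $v$ stay ordered for time $T$ with probability at most $C(v/\sqrt T)^3$, by the Karlin-McGregor formula. Since $\alpha^2\ell_*=1$, H\"older's inequality removes the drift at the price of lowering the exponent from $3$ to $5/2$. Therefore
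\begin{equation}\label{three}
\Prob(E_\ell)\le\la^C(\ell S^{-2/3})^{5/2}.
\end{equation}
This remains true if we take $E_{\ell_1}$ to be the sure event.

The event $E_\ell$ concerns only increments outside $[x-\ell,x+2\ell]$. Given all increments, $U(x)$ is confined to an interval of length $3H$, and $\chi$ confines $V(x)$ to one of length $\la^CS^{1/3}$. So the integration over heights contributes $\la^CS^{-1/3}$. In particular the first term of \eqref{dyadic}, which requires $E_{\ell_0}$, contributes at most $\la^C\eps S^{-2}$ to \eqref{site}.

\emph{Taylor expansion.} Let $\Theta$ be any other term of \eqref{dyadic}, with index $\ell$. It does not depend on $(F,G)$ inside $(x,x+\ell)$. Condition on the landscapes, on the auxiliary Brownian motions, and on $(F,G)$ up to the start $x'$ of $e_k$. For $y\in[x',x+\ell]$ and $w<-H$, restart $(U,V)$ from $(w,v)$ at $y$. Let $h(y,w,v)$ be the expectation of $\chi\Theta$ times the product of $p'$ over the subsequent excursions. Let $m$ and $m'$ be the laws of $(\tau,\zeta)$ weighted by $p$ and $p'$. By the strong Markov property we must estimate
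\begin{equation}\label{cond}
\int h\big(x'+\tau,-2H,V(x')+\zeta\big)\,(m-m')(d\tau,d\zeta).
\end{equation}
The signed measure $m-m'$ lives on $[0,R]\times[-R,R]$ and has total variation at most $2\eps$. Its integrals of $1,\tau,\zeta^2$ are at most $\kappa$ in absolute value. Its integral of $\zeta$ is zero, because $p$ and $p'$ are symmetric in $F$ and $G$.

Put $\ell'=\ell/(10\la)$, and let $\varphi$ be a fixed smooth probability density rescaled to $[\ell',2\ell']$. Run the process from $U=-2H$ until $U$ hits $-H$, or until an independent time with density $\varphi$, whichever is first. In the first case another excursion follows and returns $U$ to $-2H$. The weighted effect is a convolution in $(y,v)$ with a positive measure $\nu$ of mass at most $2/3$. The second case has density
\[
q(y,w,v)=\varphi(y)\,[\mathsf g_y(w+2H)-\mathsf g_y(w)]\,\mathsf g_y(v),\qquad w<-H,
\]
where $\mathsf g_y$ is the centered Gaussian density of variance $4y$. Iterate $\lceil\la\rceil$ times, which uses length less than $\ell/2$. Up to a negligible error, \eqref{cond} is then the integral of $h(x'+\cdot,\cdot,V(x')+\cdot)$ against
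\[
\sum_{0\le j<\la}\nu^{*j}*(m-m')*q ,
\]
where the convolutions are in $(y,v)$. We have $\|\partial_y^i\partial_v^jq\|_1\le CH(\ell')^{-1/2-i-j/2}$ for $i+j\le3$. Expand $q(y-\tau,w,v-\zeta)$, keeping the terms $1,\tau,\zeta,\zeta^2$. This gives
\[
\|(m-m')*q\|_1\le\la^C\ell^{-1/2}(\kappa+\eps\ell^{-3/2}).
\]
Restarting points with $|w|+|v-V(x')|>\la^C\sqrt\ell$ carry negligible mass. From every other point, the argument leading to \eqref{three} applies. So $|h|$ is at most twice the conditional probability of $E_\ell$, up to terms with negligible integral.

Finally, the factors to the left of $e_k$ require $U\le H$ on $[x-\ell,x]$. Given $U(x)\ge-2H$, this has probability at most $CH\ell^{-1/2}$, independently of $E_\ell$. The total contribution of $\Theta$ is at most
\[
\la^CS^{-1/3}\,\ell^{-1}(\kappa+\eps\ell^{-3/2})\,(\ell S^{-2/3})^{5/2}\le\la^C(\eps S^{-2}+\kappa S^{-1}).
\]
There are fewer than $\la$ terms, so \eqref{site} follows.
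\end{proof}

\begin{lemma}\label{sup}
For moderate $T\ge\la^C$ we have $d^T_R(Y_T,Y'_T)\le\la^C(\eps T^{-5/4}+T\kappa)$.
\end{lemma}

\begin{proof}
At scale $T$ we may assume that $\sup f=0$ and $|\sup g|\le\la^C$. Otherwise both probabilities are negligibly close to $0$, or both to $1$. Put $S=T^{99/100}$, $F=fL_{T-S}$ and $G=L_{T-S}g$. Outside a negligible event, the following hold on a window of size $\la^C$ at scale $T$. We have $|F|,|G|\le\la^C$ at scale $T$. At scale $S$, both functions are regular, and $F+G\le-H$ at the ends of the window. By \eqref{longeq} at scale $1$, the differences $r_I(F,G)$ are at most $\la^CT\eps$, up to terms of negligible mean. This includes the case where $I$ is the whole window.

Work at scale $S$. If $F+G>H$ at an integer point, both conditional probabilities are negligible. Otherwise cut the window at all integer points where $F+G\le-H$. By \eqref{jump} and (A4), the conditional probabilities factor over the resulting intervals $I$, up to negligible errors. So their difference is at most $\sum_I|r_I(F,G)|+\negl$. An interval longer than $R$ requires $|F+G|\le H$ at about $R$ consecutive integers. In our range of heights this has negligible $\mu\otimes\mu$ measure, because $R=\la^2H^2$.

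Apply Proposition \ref{fred}(c) to $F$ and to $G$, on intervals of length $\delta^2=2R(S/T)^{2/3}$ at scale $T$. For a large absolute $k$, the exceptional measure contributes at most $\la^CT^C\eps\delta^k\le\la^C\eps T^{-2}$. There are at most $\la^C\delta^{-2}$ integer intervals $I$ of length at most $R$. For each of them, sum Lemma \ref{scatter} over the unit squares covering the range of heights. That range has measure $\la^C$ at scale $T$, and the two densities cost $\delta^{-2}$. The total is at most
\[
\la^C\delta^{-4}(\eps S^{-4/3}+\kappa)\le\la^CT^{1/75}(\eps T^{-1.32}+\kappa).\qedhere
\]
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{pert}]
Subtract \eqref{lin} for $W'$ from \eqref{lin} for $W$. For slab $j$ put $T_j=\min(t_j^-,t_j^+,K^{9/10})$. After transposing if necessary, $t_j^+\ge t_j^-$.

At most $\la^C$ slabs have $T_j$ too small for Lemma \ref{sup}, and they include the first. For these, compare each of $W_{s_j}$ and $W'_{s_j}$ with $L_{s_j}$ by Lemma \ref{thin}. Each contributes at most $\la^C\eps K^{-1/4}$.

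For the other slabs, condition on $fL_{t_j^--T_j}$. Apply Lemma \ref{thin} to $Y_{T_j}$ and $Y'_{T_j}$, with $Z=L_{t_j^+-T_j}$ and $D=CR$. By Lemma \ref{sup} their total contribution is at most
\[
\la^C\sum_j(T_j/K)^{1/4}(\eps T_j^{-5/4}+T_j\kappa)\le\la^C(\eps K^{-1/4+1/10}+K^2\kappa).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{tune}]
Let $\rho=\la^{C_1}\eps$, with $C_1$ to be chosen, and let $\Phi(z)=\mom(L_1^{\theta_*+z})$ for $|z|\le\rho$. By Proposition \ref{fred}(a), $\Phi$ is continuous, and these landscapes satisfy \eqref{close} with $\la^C\rho$ in place of $\eps$. If $|z-z'|=\rho$, then Theorem \ref{pert} and \eqref{ident} give
\[
c\rho\le\la^C\big(\rho K_1^{-1/7}+K_1^2|\Phi(z)-\Phi(z')|\big).
\]
Take $K_1$ to be a large absolute power of $\la$. Then $|\Phi(z)-\Phi(z')|\ge\la^{-C_2}\rho$, with $C_2$ independent of $C_1$.

On the sphere $|z|=\rho$, the maps $z\mapsto\Phi(\frac z{1+s})-\Phi(\frac{-sz}{1+s})$, $0\le s\le1$, therefore have no zeros. For $s=1$ the map is odd, so it has odd degree by Borsuk's theorem. For $s=0$ it is $\Phi-\Phi(0)$. It follows that $\Phi$ takes every value at distance less than $\la^{-C_2}\rho$ from $\Phi(0)$.

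Since $|\mom(W_1)-\Phi(0)|\le3R^2\eps$, the choice $C_1=C_2+21$ gives $\theta$ with $\mom(L^\theta_1)=\mom(W_1)$. Apply Theorem \ref{pert} with $W'=L^\theta$ and $\kappa=0$.
\end{proof}

\section{Tracy-Widom fluctuations for the polymer}\label{secpoly}

Put $\Delta=2\beta^2$ and $\omega=e^{\beta\xi}/\E e^{\beta\xi}$. Give the vertex $(i,j)$ the time $\Delta^2(i+j-2)/2$ and the position $\Delta(i-j)/2$. For $t\in\Delta^2\mathbb N$ and $x,y\in\Delta\Z$ let
\[
Z_t(x,y)=\Delta^{-1}4^{-t/\Delta^2}\sum_{\mathbf x:(0,x)\to(t,y)}\ \prod_{v\in\mathbf x,\ v\ne(0,x)}\omega_v,\qquad W_t=\log Z_t+\frac t{12}.
\]
Extend these to be constant on lattice cells. Then $Z_{s+t}(x,y)=\int Z_s(x,z)Z_t(z,y)\,dz$, with independent factors. For $t=\Delta^2(N-1)$,
\begin{equation}\label{convert}
\log Z^N_\beta=W_t(0,0)+(N-1)\Big(\log4+2\log\E e^{\beta\xi}-\frac{\Delta^2}{12}\Big)+\log\Delta+\beta\xi_{1,1}.
\end{equation}
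All durations below lie in $\Delta^2\mathbb N$, and ``halves'' are equal up to one lattice step.

Tails will be controlled by a single random variable. Let $q_t(w)$ equal $w^2$ for $|w|\le t^{1/3}$, continued along its tangents beyond. At scale $t$, with $w=y-x$, define
\[
\Xi_t=\sup_{|x|\le1,\ y\in\R}\big[W_t+0.99\,q_t(w)+|w|\big]\ \vee\sup_{|x|\le1,\ |w|\le t^{1/3}+3}\big[-W_t-1.01\,w^2+|w|\big].
\]
Write $\Xi^a_t$ for the same quantity formed from $W_t-at$. Then $|\Xi^a_t-\Xi^{a'}_t|\le|a-a'|t^{2/3}$.

\subsection{The initial scales}

\begin{lemma}\label{start}
There is an absolute $C_*$ with the following property. Given $D$ and $\eta>0$, there is $T_0\ge1$ such that, for every $T_1$ and all sufficiently small $\beta$,
\[
\E e^{\Xi_t}\le C_*\quad(1\le t\le T_1),\qquad d^t_D(W_t,L_t)\le\eta\quad(T_0\le t\le T_1).
\]
\end{lemma}

\begin{proof}
As $\beta\to0$, the finite-dimensional laws of $Z_t(x,y)$ converge to those of $2\mathcal Z(0,2x;2t,2y)$ \cite{AKQ}. Here $\mathcal Z$ is the fundamental solution of $\partial_t\mathcal Z=\frac12\partial_y^2\mathcal Z+\mathcal Z\dot{\mathcal W}$. Let $W^0_t$ be the corresponding limit of $W_t$. At scale $t$ it converges in law to $L_1$ as $t\to\infty$, locally uniformly \cite{W}.

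At scale $t$, the variable $\sup_{|y|\le1}|W^0_t(0,y)+y^2|$ has tail $Ce^{-cv^{9/8}}$, uniformly in $t\ge1$. This follows from the one-point bounds of \cite{CG1,CG2} and the spatial bound of \cite{CGH}. Shear invariance, transposition and the quadrangle inequality extend it to $|W_t^0(x,y)+(x-y)^2|$ on every unit square. Summing over squares bounds $\E e^{\Xi_t}$ for $W^0$ by an absolute constant.

Both assertions now follow, the second by Proposition \ref{fred}(a), once we have locally uniform convergence as $\beta\to0$ and uniform integrability. We prove that, for fixed $p$, for $1\le t\le T_1$ and at lattice points,
\begin{gather*}
\|Z_t(x,y)\|_p\le Ce^{-c(x-y)^2},\qquad\|Z_t(x,y)-Z_t(x',y')\|_p\le C(|x-x'|+|y-y'|)^{1/4},\\
\|1/Z_t(x,y)\|_p\le C\quad\text{for bounded }|x-y| .
\end{gather*}
In the rest of this proof, constants may depend on $p$, $T_1$ and the law of $\xi$. Interpolating the first two bounds, and applying Kolmogorov's criterion to $Z_t$ and $1/Z_t$, then gives what is needed.

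Let $p_k$ be the $k$-step transition probability of the walk, and let $z_k$ be the partition function with mean $p_k$. Duhamel's formula and Burkholder's inequality give
\[
\|z_k(w)\|_p^2\le Cp_k(w)^2+C\beta^2\sum_{0<j<k}\sum_vp_{k-j}(w-v)^2\|z_j(v)\|_p^2 .
\]
Since $p_k^2\le Ck^{-1/2}p_k$ and $\beta^2\sqrt k\le C$, iteration yields $\|z_k(w)\|_p^2\le Ck^{-1/2}p_k(w)$. This is the first bound. The second follows in the same way from
\[
|p_k(w)-p_k(w')|^2\le Ck^{-3/4}|w-w'|^{1/2}(p_k(w)+p_k(w')).
\]

For negative moments we adapt the concentration argument of \cite{CH}. Let $\zeta$ be two-sided exponential. Comparing integrated tails on either side of $1$ shows that $\omega$ is dominated in convex order by $e^{A\beta\zeta}/\E e^{A\beta\zeta}$, for a large constant $A$ and small $\beta$. As $Z^{-p}$ is convex in each weight, we may use the latter weights. Let $\pi_v$ be the polymer probability of visiting $v$. The second moment bound above, applied on both sides of $v$, gives $\beta^2\sum_v\E(Z\pi_v)^2\le C$. By the Paley-Zygmund inequality, the set $\mathcal G=\{Z\ge c,\ \beta^2\sum\pi_v^2\le C\}$ has probability at least $c$. For $\zeta'\in\mathcal G$, Jensen's inequality gives, for any fixed $c_0>0$ and small $\beta$,
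\[
-p\log Z(\zeta)\le C+pA\beta\sum_v\pi_v(\zeta')|\zeta_v-\zeta'_v|\le C+c_0\sum_v\min(|\zeta_v-\zeta_v'|^2,|\zeta_v-\zeta_v'|).
\]
For a small absolute $c_0$, Maurey's inequality \cite{M} says that the infimum over $\zeta'\in\mathcal G$ of the last term has exponential moment at most $1/\Prob(\mathcal G)$. This is the third bound.
\end{proof}

\subsection{Tails and admissibility}\label{geom}

The next two lemmas hold equally for $W_t-at$ with $|a|\le1$.

\begin{lemma}\label{double}
Let $t_1,t_2\ge1$ be the halves of $t$, and suppose that $\E e^{\Xi_{t_i}}\le C_1$, where $C_1\ge1$. Let $\Xi_{t,\rho}$ be $\Xi_t$ with the suprema restricted to $|w|\ge\rho$. Then $\E e^{\frac54\Xi_{t,\rho}}\le CC_1^2e^{-c\rho}$ for $\rho\ge0$.
\end{lemma}

\begin{proof}
Work at scale $t$, and let $w_1,w_2$ be the displacements in the two halves. Let $\Xi'$ belong to the first half. Let $\Xi''_j$ belong to the second half started from cell $j$, the cells being of unit length at scale $t_2$. Since $(t/t_i)^{1/3}\ge5/4$, these variables enter with coefficients at most $4/5$. The terms $|w_i|$ enter with coefficients at least $5/4$. In unscaled units $q_t$ is convex and homogeneous of degree one in $(t,w)$, so it is subadditive.

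For the upper bound, estimate the integral over the midpoint by a sum over cells. Then use that the $\ell^{t^{1/3}}$ norm is at most the $\ell^{5/4}$ norm. For the lower bound, integrate only over midpoints within $1/20$ of the straight line. There the parabolas add up to within $C$, and at scale $t_i$ we have $|w_i|\le t_i^{1/3}+3$. In both cases a surplus $\frac14(|w_1|+|w_2|)$ remains, so
\[
e^{\frac54\Xi_{t,\rho}}\le C(1+e^{\Xi'})\sum_{j\in\Z}e^{-c(|j|+\rho)}(1+e^{\Xi''_j}).
\]
Here $\Xi'$ is a maximum over boundedly many starting cells. Take expectations, using independence.
\end{proof}

\begin{lemma}\label{admlem}
Suppose that $\E e^{\Xi_s}\le C_1$ for $1\le s\le t$, and that $\beta$ is small.
\begin{itemize}
\item[(i)] Let $u\ge1$, $D\ge2$ and $r\le D^{-C}$, with $C(u+D)\le(r^{3/2}t)^{1/100}$. Then the bounds in (A1) and (A2) hold at scale $t$, outside an event of probability $CC_1(Du/r)^Ce^{-u}$.
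\item[(ii)] Fix $C_1$, and take any $t'\in[n,t]$ as the unit of scale. Then $(W_s)_{s\le t}$ is admissible, uniformly in $\beta$ and $t'$.
\end{itemize}
\end{lemma}

\begin{proof}
(A1) follows by bounding the translate of $\Xi_t$ to cell $j$ by $u+2\log(2+|j|)$. For the rest we use a standard midpoint argument; compare \cite{BSaS}.

Consider a slab of large duration $s$, at scale $s$. Suppose that, for this slab and its halves, the translates of $\Xi$ are at most $u+2\log(2+\text{distance to the window})$. Let a polymer cross the slab between points of the window at distance $d$, with $d+C\sqrt u\le s^{1/3}/10$. Moving its midpoint by $w$ from the straight line costs a convex function of $w$. For $|w|\le s^{1/3}/4$ this function is at least $3.9w^2-0.02d^2-Cu$. Hence
\begin{equation}\label{mid}
|w|\le d/10+C\sqrt u\quad\text{with polymer probability at least }1-e^{-s^{1/3}}.
\end{equation}
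Each half then has displacement at most $0.97d+C\sqrt u$ at its own scale, because $0.61\cdot2^{2/3}<0.97$.

Apply \eqref{mid} repeatedly to the last half, down to a duration $s$ comparable to $r^{3/2}t$. Since $r\le D^{-C}$, the polymer from $x$ to $y$ enters this last slab within $C\sqrt u\,s^{2/3}$ of $y$, with polymer probability at least $1/2$. For such an entry point $z$ and $|y'-y|\le Cs^{2/3}$, we have $Z_s(z,y)\le e^{Cus^{1/3}}Z_s(z,y')$. Integrating over $z$ gives (A2) in $y$. The argument in $x$ uses first halves. A union bound over scales and cells proves (i).

For (ii), let $t$ now denote any moderate multiple of $t'$. By (A1), the integral defining $Z_{t_1+t_2}$ may be restricted to a moderate window. By (A2) with $r=n^{-1/3}$, its logarithm then differs from $W_{t_1}W_{t_2}$ by a tiny amount at scale $t$. The law of $W_t$ is invariant under lattice translations, and (A2) handles the remainder. Transposition only moves one weight from the end of the path to its start, which is a tiny error by \eqref{ass}. This proves (A3).

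For (A4), consider a polymer with equal endpoints. Apply \eqref{mid} to all dyadic subintervals down to a duration $s$ comparable to $t^{1/4}$, using $u+Ck$ in generation $k$. At the resulting times the polymer is within $C\sqrt u\,t^{2/3}$ of its endpoints. In each last subinterval, the paths that move by $t^{2/3}$ have expected weight at most $C\exp(-ct^{4/3}/s)$, by the reflection principle. The total weight is at least $e^{-Cs}$. By Markov's inequality such paths have polymer probability at most $e^{-t}$, simultaneously for all relevant endpoints on a grid of unscaled mesh about $1$.

Polymer measures are stochastically monotone in their endpoints. This first removes the restriction to the grid. It then shows, at scale $t$, that every polymer in the window stays within $C\sqrt u$ of $[x\wedge y,x\vee y]$ with polymer probability at least $1/2$. The free energy of the paths that do so is the kernel required in (A4).
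\end{proof}

By the proof of Lemma \ref{start}, $L_1$ is a locally uniform limit in law of kernels to which Lemma \ref{admlem} applies with $C_1=C_*$. So the landscape satisfies (A2) and (A4). It satisfies (A1) and (A3) by (L1). There is slack in the constants $\frac12$ and $2$ of (A1), so small changes of $b$ and $\gamma$ preserve admissibility, for the landscape and for the polymer.

\subsection{Proof of Theorem \ref{main}}

We choose a large $C_0\ge C_*$, then a large $k_0$, then $T_0$, and finally $\beta_0$. Round $T_0$ up to a lattice duration. Put $t_k=2^kT_0$ and $R_k=2(\log2^k)^{20}$. We claim that for each $k\ge k_0/2$ there is $\theta_k=(a_k,b_k,\gamma_k)$, with $|b_k-1|+|\gamma_k-1|\le10^{-3}$, such that
\begin{equation}\label{ind}
d^t_{R_k}(W_t,L^{\theta_k}_t)\le2^{-k/100},\qquad\E e^{\Xi_t^{a_k}}\le C_0\qquad(t_k\le t\le3t_k).
\end{equation}
By Lemma \ref{start} we can choose $T_0$ and $\beta_0$ so that this holds with $\theta_k=\theta_*$ for $k\le k_0$, and so that $\E e^{\Xi_t}\le C_*$ for $1\le t\le3t_{k_0}$.

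Assume the claim up to $k\ge k_0$. Consecutive ranges of $t$ overlap, so \eqref{ident} and summation give
\begin{equation}\label{cauchy}
\|\theta_j-\theta_i\|_{t_i}\le C2^{-i/100},\qquad k_0/2\le i\le j\le k .
\end{equation}
In particular $\E e^{\Xi^{a_k}_t}\le2C_0$ for $1\le t\le3t_k$. By Lemma \ref{double}, the same expectation is at most $CC_0^2$ for $t\le3t_{k+1}$.

\emph{The distance.} Let $j=k-\lceil A\log_2k\rceil$ for a large absolute $A$, and let $n=2^j$. Then $\la$ is comparable to $k^2$. Consider the family $s\mapsto(W_{st_j}-a_jst_j)/b_j$ at scale $\gamma_jt_j$. This normalization turns $L^{\theta_j}$ into $L$. By \eqref{cauchy} we have $|a_k-a_j|t_{k+1}^{2/3}\le1$. So by Lemma \ref{admlem} the family is admissible for $st_j\le3t_{k+1}$. By \eqref{ind}, \eqref{cauchy} and Proposition \ref{fred}(a), it satisfies \eqref{close} with $\eps=\la^C2^{-j/100}$.

For $t_{k+1}\le t\le3t_{k+1}$, the ratio $K=t/t_j$ lies in $[k^A,12k^A]$. Corollary \ref{tune} therefore gives $\theta_{k+1}$ with
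\[
d^t_{R_{k+1}}(W_t,L_t^{\theta_{k+1}})\le k^{C+A/100-A/7}\,2^{-k/100}\le2^{-(k+1)/100}.
\]
Now \eqref{cauchy} extends to $k+1$. With $i=k_0$ it gives the required bound on $b_{k+1}$ and $\gamma_{k+1}$.

\emph{The moment.} Subtract $a_{k+1}t$ from $W_t$, and put $v=\log(C_0/2)$. Let $t_{k+1}\le t\le3t_{k+1}$. Lemma \ref{double} applies with $C_1=2C_0$. Taking $\rho=Cv$ gives $\Prob(\Xi_{t,\rho}>0)\le C_0^{-20}$.

On the region $|x|\le1$, $|w|\le\rho$, apply Lemma \ref{admlem}(i) with $u=Cv$ and $r=v^{-C}$. Outside an event of probability $C_0^{-20}$, the suprema defining $\Xi_t$ are within $2$ of their values on a grid of $v^C$ points. We have just bounded the distance to $L_t^{\theta_{k+1}}$, and $|b_{k+1}/\gamma_{k+1}-1|<0.003$. So each grid value exceeds $v-2$ with probability at most $Ce^{-cv^{3/2}}+C2^{-k/100}$. For $C_0$ large and then $k_0$ large, we get $\Prob(\Xi_t>v)\le3C_0^{-20}$. By H\"older's inequality,
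\[
\E e^{\Xi_t}\le C_0/2+(CC_0^2)^{4/5}(3C_0^{-20})^{1/5}\le C_0 .
\]
This closes the induction. None of the requirements on $k_0$ involved $T_0$ or $\beta$.

By \eqref{cauchy}, $\theta_k$ converges to some $\theta=(a,b,\gamma)$, and $\|\theta-\theta_k\|_{t_k}\le C2^{-k/100}$. The density of $F_{\rm GUE}$ is bounded and decays rapidly, so \eqref{ind} gives
\[
\sup_r\Big|\Prob\Big(\frac{W_t(0,0)-at}{b(\gamma t)^{1/3}}\le r\Big)-F_{\rm GUE}(r)\Big|\le C(t/T_0)^{-1/100},\qquad t\ge t_{k_0}.
\]
By \eqref{convert}, the theorem holds with
\[
\mathfrak f(\beta)=\log4+2\log\E e^{\beta\xi}+4\beta^4\big(a-\tfrac1{12}\big),\qquad\sigma(\beta)=b\gamma^{1/3}(4\beta^4)^{1/3}.
\]
The remaining terms in \eqref{convert} are of order one, and bounded values of $N\beta^4$ are covered by the constant $C$.

Finally, $|b-1|+|\gamma-1|\le C2^{-k_0/100}$, and $k_0$ can be taken arbitrarily large as $\beta\to0$. For fixed $\beta$ the limit law determines $\sigma(\beta)$, whatever $k_0$ was used. Hence $\sigma(\beta)/(4\beta^4)^{1/3}\to1$.\qed

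\appendix
\section{Estimates from the formula of Matetski, Quastel and Remenik}

\subsection{The Fredholm series}

Let $f$ be supported in $[-D,D]$; we may take it upper semicontinuous. Let $\phi$ be continuous on $J=[x_-,x_+]\subset[-D,D]$. We use the continuum statistics formula \cite[Proposition 4.4]{MQR}, with the scattering operator in its form for compactly supported data; see also \cite[Section 1.1]{QR}. Written as a series over Brownian paths, it reads
\begin{equation}\label{series}
\Prob(fL_t\le\phi\text{ on }J)=\sum_{k\ge0}\frac{(-1)^k}{k!}\int\rho_k(\omega_1,\dots,\omega_k)\prod_{i=1}^k\one\{\omega_i\not\le\phi\}\,\mu(d\omega_i).
\end{equation}
Here $\rho_k=\det[\mathsf K(\omega_i(x_+),\omega_j(x_-))]_{i,j\le k}$, and
\begin{gather*}
\mathsf K(v,v')=\int\mathsf A_{t,-x_+-D}(v-\omega'(-D))\,\mathsf A_{t,x_--D}(v'-\omega'(D))\,\one\{f\not\le\omega'\}\,\mu(d\omega'),\\
\mathsf A_{t,x}(w)=t^{-1/3}e^{2x^3/(3t^2)+xw/t}\operatorname{Ai}(t^{-1/3}w+t^{-4/3}x^2).
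\end{gather*}
Below, $\Lambda$ denotes a quantity of the form $D^C$, which may increase from one occurrence to the next.

Let $\dist(w)$ be the distance from $w\in\mathbb C$ to $[0,\infty)$. For complex $t,x$ with $|t-1|\le1/10$ and $|x|\le3D$, the asymptotics of the Airy function give
\[
|\mathsf A_{t,x}(w)|\le\exp\big(\Lambda-2\operatorname{Re}w+\Lambda\dist(w)^{3/2}\big).
\]
Put $\mathsf E(v)=\exp(\Lambda-\operatorname{Re}v+\Lambda\dist(v)^{3/2})$. The function $\dist$ is subadditive, and $|v|\le\operatorname{Re}v+2\dist(v)$. Hence $|\mathsf A_{t,x}(v'-z)|\le e^{-|v|}\mathsf E(v)\mathsf E(-z)$ whenever $|v'-v|\le20$. We claim that, for all complex $v_i,z_j$,
\begin{equation}\label{detbound}
\big|\det[\mathsf A_{t,x}(v_i-z_j)]_{i,j\le k}\big|\le e^{Ck-ck^{4/3}}\prod_i\mathsf E(v_i)\mathsf E(-z_i).
\end{equation}
Group the $v_i$ by unit squares, with $k_Q$ of them in the square $Q$. From the $l$-th row of a group subtract its polynomial interpolation from the earlier rows of that group. By Cauchy's estimate this gains a factor $C2^{-l}$. So the determinant is at most $k!\,C^k\exp(-c\sum k_Q^2-\sum|v_i|)$ times the product in \eqref{detbound}. Either half of the $v_i$ have modulus at least $k^{1/3}$, or half of them lie in $Ck^{2/3}$ squares. In both cases \eqref{detbound} follows.

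Andr\'eief's identity writes $\rho_k$ as an integral of two such determinants over $k$ paths $\omega'$. Suppose that $f\le\Lambda$ and $\phi\ge-\Lambda$. Then each $\omega'$ must go below $\Lambda$, and each $\omega_i$ must go above $-\Lambda$. Gaussian tails beat the power $3/2$, so the factors $\mathsf E$ integrate to at most $e^\Lambda$ for each path. Thus
\begin{equation}\label{abs}
\text{the $k$-th integral in \eqref{series}, with absolute values inside, is at most }e^{\Lambda k-ck^{4/3}}.
\end{equation}
The sum of these bounds is at most $e^\Lambda$.

We convert this into polynomial bounds with the following fact.

\begin{lemma}\label{markov}
Let $\Phi$ be analytic on the unit disc, with values in a Banach space. Suppose that $\|\Phi\|\le e^\Lambda$ on the disc and $\|\Phi\|\le\Lambda$ on $[0,\frac12]$. Then $\|\Phi^{(j)}\|\le C_j\Lambda^{2j+1}$ on $[0,\frac12]$.
\end{lemma}

\begin{proof}
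The Taylor polynomial of degree $C_j\Lambda$ approximates $\Phi$ and its first $j$ derivatives to within $1$ on $[0,\frac12]$. Apply Markov's inequality for polynomials, after composing with a linear functional.
\end{proof}

\begin{lemma}\label{density}
The law of $(fL_t)|_J$ has the following density with respect to $\mu$:
\[
\varrho(\phi)=\sum_{k\ge0}\frac{(-1)^k}{k!}\int\rho_{k+1}(\phi,\omega_1,\dots,\omega_k)\prod_{i=1}^k\one\{\omega_i\not\le\phi\}\,\mu(d\omega_i).
\]
\end{lemma}

\begin{proof}
Fix a level $-v$, and let $\Omega$ be the set of paths that exceed it somewhere. Put
\[
\mathcal J_k=\sum_{l\ge0}\frac{(-1)^l}{l!}\int_{\Omega^l}\rho_{k+l}\,d\mu^{\otimes l}.
\]
By \eqref{abs}, $\sum_k\mathcal J_k\,\mu^{\otimes k}/k!$ is a finite signed measure on finite configurations in $\Omega$. For $\phi\ge-v$, the event $\{\text{all }\omega_i\le\phi\}$ has mass \eqref{series}. These events determine a finite signed measure on paths. So $\max_i\omega_i\vee(-v)$ has the law of $fL_t\vee(-v)$.

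Restrict to configurations whose maximum exceeds $-v$ everywhere. If two paths share the maximum somewhere, exchange their tails at the first such point. Almost surely exactly two paths meet there. The exchange preserves $\mu^{\otimes k}$, the maximum, and membership of $\Omega$. It changes the sign of $\mathcal J_k$, which is antisymmetric in the right endpoints. So only configurations with a single top path contribute. The density of that path at $\phi$ is
\[
\sum_k\frac1{k!}\int_{\Omega^k}\mathcal J_{k+1}(\phi,\omega)\prod_i\one\{\omega_i\le\phi\}\,d\mu^{\otimes k}=\varrho(\phi).
\]
Let $v\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{fred}}

By (L1), $|L_t|\le CD^2$ on $[-D,D]^2$ outside an event of probability $Ce^{-D}$, for $t$ near $1$.

\begin{proof}[Proof of (a)]
Normalize $\sup f=0$, and let $\phi\ge-\Lambda$. By \eqref{abs}, $\Prob(fL_t\le\phi+r)$ extends analytically to $|r|\le1$, $|t-1|\le1/10$, with bound $e^\Lambda$. For real arguments it is at most $1$. By Lemma \ref{markov} it is $\Lambda$-Lipschitz in $r$, and in $t$ for $|t-1|\le1/50$. Monotone approximation extends this to $\phi=-g$ with $\sup g\le\Lambda$. This handles the parameters $a$ and $\gamma$, since the probability is at most $Ce^{-D}$ when $a+\sup g>CD^2$.

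To vary $b$, absorb $a$ into $g$. At cost $Ce^{-D}$ we may assume that $|\sup g|\le CD^2$, and we may discard values of $f$ and $g$ more than $CD^2$ below their suprema. Replacing $(f/b,g/b)$ by $(f/b',g/b')$ then changes the value by at most $CD^2|b-b'|$. Use the bound in $r$.
\end{proof}

\begin{proof}[Proof of (b)]
At cost $C\eta'+Ce^{-D}$, restrict to $f\le D$ and to outputs with $|\phi|\le\Lambda$. In Lemma \ref{density}, expand $\rho_k$ by Andr\'eief's identity. The dependence on $f$ is then through the factor $\one\{f\le D\}\prod_{i\le k}\one\{f\not\le\omega_i'\}$. This is a signed sum of $2^k$ indicators of the form $\one\{f\le\text{a continuous function}\}$. Its expectations for $f$ and $f'$ therefore differ by at most $2^k\eta$. They vanish unless each $\omega_i'$ goes below $D$. Now sum using \eqref{abs}.
\end{proof}

\begin{proof}[Proof of (c)]
Normalize $\sup f=0$. We may enlarge $D$ by a constant depending on $k$. Write the output as $r+\delta\phi((\cdot-x_-)/\delta^2)$, where $\phi$ is a path on $[0,1]$ starting from $0$. Under $\mu$, the height $r$ has Lebesgue distribution and $\phi$ is a Brownian motion. By the quadrangle inequality, the increments of $fL_1$ lie between those of $L_1(-D,\cdot)$ and $L_1(D,\cdot)$. So (L1) and chaining show that $|r|\le CD^2$ and $\|\phi\|_\infty\le CD$ outside an event of probability $Ce^{-D}$.

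Fix such an $r$. Let $\Phi(\delta)$ be the density $\varrho$ as a function of $\phi$, viewed in $L^1$ of Wiener measure restricted to $\{\|\phi\|_\infty\le CD\}$. For real $\delta\in(0,\frac12]$, its norm is at most the one-point density of $fL_1$ at $r$. That density is at most $\Lambda$, by the proof of (a).

In Lemma \ref{density}, let $B_i$ be the rescaled increments of $\omega_i$, and put $m_i=\min(\phi-B_i)$. The condition that $\omega_i$ exceeds the output somewhere becomes
\[
\omega_i(x_-)=r+\delta m_i+w_i,\qquad\omega_i(x_+)=\omega_i(x_-)+\delta B_i(1),\qquad w_i>0 .
\]
Together with $x_+=x_-+\delta^2$, these formulas make sense for complex $\delta$. By \eqref{detbound}, $\Phi$ is analytic for $|\delta|<1$, with norm at most $e^\Lambda$. Let $P_\delta$ be its Taylor polynomial of degree $k-1$ at $0$. By Lemma \ref{markov},
\[
\|P_\delta\|_1\le D^{C_k},\qquad\|\Phi(\delta)-P_\delta\|_1\le D^{C_k}\delta^k .
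\]
Differentiating the series shows that $P_\delta$ is a polynomial of degree at most $k$ in $\phi(1)$ and the functionals $\E[m_1^iB_1(1)^j\mid\phi]$, $i+j\le k$. Such polynomials form a fixed finite-dimensional space of random variables with all moments finite. For $D$ large, the restricted $L^1$ norm dominates the $L^{k+1}$ norm on this space, up to a constant $C_k$. Therefore
\[
\big\|P_\delta\one\{|P_\delta|>\delta^{-1}\}\big\|_1\le\delta^k\|P_\delta\|_{k+1}^{k+1}\le D^{C_k}\delta^k .
\]
So the part of the density above $\delta^{-1}$ has mass at most $D^{C_k}\delta^k$. Integrate over $|r|\le CD^2$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AKQ} T. Alberts, K. Khanin and J. Quastel. The intermediate disorder regime for directed polymers in dimension $1+1$. \emph{Ann. Probab.} 42 (2014).
\bibitem{BBS} M. Bal\'azs, O. Busani and T. Sepp\"al\"ainen. Non-existence of bi-infinite geodesics in the exponential corner growth model. \emph{Forum Math. Sigma} 8 (2020).
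\bibitem{BSaS} R. Basu, S. Sarkar and A. Sly. Coalescence of geodesics in exactly solvable models of last passage percolation. \emph{J. Math. Phys.} 60 (2019).
\bibitem{BCR} A. Borodin, I. Corwin and D. Remenik. Log-gamma polymer free energy fluctuations via a Fredholm determinant identity. \emph{Comm. Math. Phys.} 324 (2013).
\bibitem{BDF} A. Borodin, P. Diaconis and J. Fulman. On adding a list of numbers (and other one-dependent determinantal processes). \emph{Bull. Amer. Math. Soc.} 47 (2010).
\bibitem{BSS} O. Busani, T. Sepp\"al\"ainen and E. Sorensen. The stationary horizon and semi-infinite geodesics in the directed landscape. \emph{Ann. Probab.} 52 (2024).
\bibitem{CH} P. Carmona and Y. Hu. On the partition function of a directed polymer in a Gaussian random environment. \emph{Probab. Theory Related Fields} 124 (2002).
\bibitem{CP} E. Cator and L. Pimentel. On the local fluctuations of last-passage percolation models. \emph{Stochastic Process. Appl.} 125 (2015).
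\bibitem{CG1} I. Corwin and P. Ghosal. Lower tail of the KPZ equation. \emph{Duke Math. J.} 169 (2020).
\bibitem{CG2} I. Corwin and P. Ghosal. KPZ equation tails for general initial data. \emph{Electron. J. Probab.} 25 (2020).
\bibitem{CGH} I. Corwin, P. Ghosal and A. Hammond. KPZ equation correlations in time. \emph{Ann. Probab.} 49 (2021).
\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).
\bibitem{DZ} D. Dauvergne and L. Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.
\bibitem{H} J. H\"agg. Local Gaussian fluctuations in the Airy and discrete PNG processes. \emph{Ann. Probab.} 36 (2008).
\bibitem{KSZ} B. Ko{\l}odziejek, E. Sorensen and X. Zeng. KPZ and Edwards-Wilkinson scale fluctuation bounds for a generalized class of lattice growth models. arXiv:2612.24334.
\bibitem{KQ} A. Krishnan and J. Quastel. Tracy-Widom fluctuations for perturbations of the log-gamma polymer in intermediate disorder. \emph{Ann. Appl. Probab.} 28 (2018).
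\bibitem{MQR} K. Matetski, J. Quastel and D. Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).
\bibitem{M} B. Maurey. Some deviation inequalities. \emph{Geom. Funct. Anal.} 1 (1991).
\bibitem{NQR} M. Nica, J. Quastel and D. Remenik. One-sided reflected Brownian motions and the KPZ fixed point. \emph{Forum Math. Sigma} 8 (2020).
\bibitem{QR} J. Quastel and D. Remenik. KP governs random growth off a one dimensional substrate. \emph{Forum Math. Pi} 10 (2022).
\bibitem{QS} J. Quastel and S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem{R} J. Ransford. Universality of directed polymers in the intermediate disorder regime. \emph{Ann. Probab.} 53 (2025).
\bibitem{S} T. Sepp\"al\"ainen. Scaling for a one-dimensional directed polymer with boundary conditions. \emph{Ann. Probab.} 40 (2012).
\bibitem{W} X. Wu. The KPZ equation and the directed landscape. arXiv:2301.00547.
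\end{thebibliography}

\end{document}
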